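\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\veps}{\varepsilon}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\card}{\operatorname{card}}
\newcommand{\ldens}{\underline{\mathrm{dens}}}

\begin{document}

\title[Universality with dependent frequencies]{Universality of general Dirichlet series with linearly dependent frequencies}
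\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a universality theorem for general Dirichlet series whose frequencies may satisfy linear relations over $\QQ$. It implies that the Hurwitz and Lerch zeta functions are strongly universal for every irrational parameter, which settles a conjecture of Gonek.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Universality and linear independence}

By a \emph{frequency} we mean a strictly increasing sequence $(\lambda_n)_{n\geq1}$ of real numbers tending to $+\infty$. Let $D(s)=\sum_n a_ne^{-\lambda_ns}$, $s=\sigma+it$, be a general Dirichlet series. We shall need the two abscissas
\begin{align*}
\sigma_a(D)&=\inf\Big\{\sigma:\ \sum_n|a_n|e^{-\lambda_n\sigma}<+\infty\Big\},\\
\sigma_2(D)&=\inf\Big\{\sigma:\ \sum_n|a_n|^2e^{-2\lambda_n\sigma}<+\infty\Big\}.
\end{align*}
Write $\|f\|_K=\sup_K|f|$. The series $D$, or its analytic continuation, is \emph{strongly universal} in a vertical strip if
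$$\ldens\big\{\tau>0:\ \|D(\cdot+i\tau)-f\|_K<\veps\big\}>0$$
whenever $\veps>0$, $K$ is a compact subset of the strip with connected complement, and $f$ is continuous on $K$ and holomorphic in its interior. Here $\ldens$ is the lower density.

The subject began with Voronin's theorem \cite{Vor}, according to which the Riemann zeta function has this property in $\{1/2<\sigma<1\}$ for nonvanishing $f$. Consider now
$$\zeta(s;\alpha,\omega)=\sum_{n\geq0}e^{i\omega n}(n+\alpha)^{-s},\qquad\alpha>0,\ \omega\in\RR,$$
which is the Lerch zeta function, and the Hurwitz zeta function when $\omega=0$. Bagchi \cite{Bag} and Gonek \cite{Gon} showed that the Hurwitz zeta function is strongly universal in the same strip if $\alpha\in(0,1)$ is transcendental, or rational and different from $1/2$. For transcendental $\alpha$ this extends to all $\omega$ (see \cite{LG}). The remaining values of $\alpha$ are the object of Gonek's conjecture \cite[p.~122]{Gon}:
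\begin{quote}
The Hurwitz zeta function is strongly universal in $\{1/2<\sigma<1\}$ for every algebraic irrational $\alpha\in(0,1)$.
\end{quote}
The obstacle is that the numbers $\log(n+\alpha)$ may satisfy linear relations over $\QQ$, while no Euler product is available. Sourmelidis and Steuding \cite{SS} obtained a weak, effective form of the conjecture. The closest result is due to Mine \cite{Mine}: given $K$, $f$ and $\veps$, the approximation holds for all but finitely many algebraic irrational $\alpha$ near a prescribed point. The exceptional set depends on $K$, $f$ and $\veps$, so this does not give universality for an individual $\alpha$. (A proof of the conjecture was announced in the 2016 preprint \cite{Rig}. The later papers \cite{SS,Mine} treat the problem as open, and we make no use of \cite{Rig}.)

The same obstacle is present in the general theory. Following Laurin\v cikas, Schwarz and Steuding \cite{LSS}, Bayart \cite[Theorem 1.1]{Bay} proved that $D$ is strongly universal in $\{\sigma_0<\sigma<\sigma_a(D)\}$, where $\sigma_0\geq\sigma_2(D)$, under four assumptions (i)--(iv), which ensure bounded mean squares, and the two following ones:
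\begin{enumerate}
\item[(v)] for all $\alpha,\beta>0$, one has $\sum_{\lambda_n\in[x,x+\alpha/x^2]}|a_n|\gg e^{(\sigma_a(D)-\beta)x}$ as $x\to+\infty$;
\item[(vi)] $(\lambda_n)$ is linearly independent over $\QQ$.
\end{enumerate}
Bayart and Kouroupis \cite{BK} then obtained the mean square bound for much larger classes of series, but kept (v) and (vi).

Our purpose is to weaken both, and above all (vi). Three objects will measure the failure of independence.
\begin{itemize}
\item $\cN$ is the set of indices $n$ such that $\lambda_n$ is not in the $\QQ$-span of $\lambda_1,\dots,\lambda_{n-1}$.
\item $\cR$ is the set of indices that occur with a nonzero coefficient in some $\QQ$-linear relation between the $\lambda_n$.
\item $\cE(x)$ is the number of solutions of $\lambda_{n_1}+\lambda_{n_2}=\lambda_{n_3}+\lambda_{n_4}$ with all $\lambda_{n_i}\leq x$ and $\{n_1,n_2\}\neq\{n_3,n_4\}$.
\end{itemize}

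\begin{theorem}\label{thm:main}
Let $D(s)=\sum_na_ne^{-\lambda_ns}$ satisfy $\sigma_2(D)\leq\sigma_0<\sigma_a(D)<+\infty$, and put $\kappa=2(\sigma_a(D)-\sigma_0)$. Assume that:
\begin{enumerate}[{\rm(A)}]
\item for some $t_0$, $D$ continues holomorphically to $\{\sigma>\sigma_0,\ t>t_0\}$, and $\int_{t_0+1}^T|D(\sigma+it)|^2dt=O(T)$ locally uniformly in $\sigma>\sigma_0$;
\item there is $\delta>0$ such that, for all $h,\beta>0$ and all large $x$, the inequality
$$\sum_{n\in\cN,\ \lambda_n\in[y,y+h]}|a_n|\geq e^{(\sigma_a(D)-\beta)y}$$
holds for a set of $y\in[x,x+1/\delta]$ of measure at least $\delta$;
\item $\cE(x)=O(e^{(2\kappa-c)x})$ for some $c>0$ and, for every $\veps>0$,
\begin{gather*}
\card\{n\in\cR:\ \lambda_n\leq x\}=O(e^{(\kappa+\veps)x}),\\
a_n=O(e^{(\sigma_a(D)-\kappa+\veps)\lambda_n})\quad\text{for }n\in\cR.
\end{gather*}
\end{enumerate}
Then $D$ is strongly universal in $\{\sigma_0<\sigma<\sigma_a(D)\}$.
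\end{theorem}

Under (vi), every index belongs to $\cN$, the set $\cR$ is empty and $\cE=0$. Thus (C) is void and (B) is weaker than (v). Since (A) is verified in \cite[Theorem 4.3]{Bay} and in \cite{BK}, Theorem \ref{thm:main} contains the criteria of these two papers.

The exponent $2\kappa$ in (C) cannot be increased. Indeed, $\sum_n(-1)^nn^{-s}=(2^{1-s}-1)\zeta(s)$ satisfies all the assumptions with $\sigma_0=1/2$ and $\kappa=1$, except that $\cE(x)$ has order $xe^{2x}$. This series is not strongly universal. By the Bohr--Landau theorem it has $o(T)$ zeros up to height $T$ in any closed substrip of $\{1/2<\sigma<1\}$, whereas strong universality would give $\gg T$ zeros, as in Corollary \ref{cor:zeros} below.

\subsection{Hurwitz and Lerch zeta functions}

Our main application includes Gonek's conjecture.

\begin{theorem}\label{thm:lerch}
For every irrational $\alpha>0$ and every $\omega\in\RR$, the function $\zeta(\cdot;\alpha,\omega)$ is strongly universal in $\{1/2<\sigma<1\}$.
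\end{theorem}

For the Hurwitz zeta function, the following consequence was known for infinitely many algebraic irrational $\alpha$ by \cite{Mine}.

\begin{corollary}\label{cor:zeros}
Let $\alpha>0$ be irrational, let $\omega\in\RR$ and let $1/2<\sigma_1<\sigma_2<1$. For large $T$, $\zeta(\cdot;\alpha,\omega)$ has $\gg T$ zeros in $\{\sigma_1<\sigma<\sigma_2,\ 0<t<T\}$.
\end{corollary}

Theorem \ref{thm:lerch} is the case $P=X+\alpha-1$, $Q=1$, $\gamma=0$ of the next statement. For $q=d-1$, it was obtained in \cite[Example 1.2]{Bay} and \cite{BK} under the additional hypothesis that $(\log P(n))$ is linearly independent over $\QQ$. We agree that $(\log1)^\gamma=1$.

\begin{theorem}\label{thm:poly}
Let $P,Q\in\RR[X]$ have degrees $d\geq1$ and $q\geq0$, with $P(n)>0$ for all integers $n\geq1$, and let $\omega,\gamma\in\RR$. Assume that $P$ is not of the form $b(X+r)^d$ with $r\in\QQ$. Then
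$$D(s)=\sum_{n\geq1}Q(n)(\log n)^\gamma e^{i\omega n}P(n)^{-s}$$
is strongly universal in $\{(2q+1)/2d<\sigma<(q+1)/d\}$.
\end{theorem}

For instance, $\sum_n(n^2+1)^{-s}$ and $\sum_n(n(n+1))^{-s}$ are strongly universal in $\{1/4<\sigma<1/2\}$. The example of $\zeta$ shows that the restriction on $P$ cannot simply be dropped. We obtain nothing for the excluded polynomials; see Question \ref{q:rational}.

\subsection{Organisation of the paper}

As in Bagchi's method, the problem is to find the support of a random Dirichlet series. The idea of compensating, block after block, the dependent terms by the free ones goes back to Cassels \cite{Cas}, who worked in the half-plane of absolute convergence. Inside the strip, one must also produce a set of characters of positive measure, and control the effect of each correction on all later terms. We make the corrections by multiplying the Haar measure by a Riesz product whose coefficients depend on the earlier terms. The main point is Proposition \ref{prop:key}: a correction of size $e^{\theta x}$ disturbs the dependent terms only by $e^{(\theta-\eta)x}$. After finitely many improvements of the exponent, the corrections can be stopped.

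Section \ref{sec:aux} gathers three lemmas and Section \ref{sec:conv} introduces the random model. Proposition \ref{prop:key} is proved in Section \ref{sec:key}, and Theorem \ref{thm:main} in Section \ref{sec:support}. The applications are treated in Section \ref{sec:examples}.

\section{Auxiliary results}\label{sec:aux}

Replacing $\lambda_n$ by $\kappa\lambda_n$ and $a_n$ by $a_ne^{(\kappa-\sigma_a(D))\lambda_n}$ amounts to an affine change of the variable $s$, and it preserves the assumptions of Theorem \ref{thm:main}. Until the end of Section \ref{sec:support}, we therefore make these assumptions with
$$\sigma_0=1/2,\qquad\sigma_a(D)=1,\qquad\kappa=1,\qquad 0<c\leq1.$$
All rectangles are closed and have sides parallel to the axes. Given $h>0$, we put, for each integer $l\geq0$,
$$x_l=lh,\qquad I_l=\{n:\ x_l\leq\lambda_n<x_{l+1}\},\qquad m_l=\sum_{n\in I_l\cap\cN}|a_n|,$$
and
$$\phi_l(s)=\frac1{m_l}\sum_{n\in I_l\cap\cN}|a_n|e^{-\lambda_ns},$$
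with $\phi_l=0$ if $m_l=0$. The first lemma allows us to imitate a term of the series with later blocks.

\begin{lemma}\label{lem:shift}
Let $K\subset\{\sigma>0\}$ be compact, let $\beta\in(0,1)$ and let $h>0$ be small enough. For every large $l$, there are a set $Y_l$ of integers $k\in(l,2l]$ with $m_k\geq e^{(1-\beta)x_k}$, and functions $b_{l,k}$ on $[x_l,x_{l+1}]$, $k\in Y_l$, such that for all $y\in[x_l,x_{l+1}]$,
$$|b_{l,k}(y)|\leq e^{\beta x_l},\qquad\Big\|e^{-ys}-\sum_{k\in Y_l}b_{l,k}(y)\phi_k(s)\Big\|_K\leq e^{-2x_l}.$$
\end{lemma}

\begin{proof}
Fix an integer $A\geq16/\delta^2$ and put $J=\lfloor\beta x_l/2A\rfloor$. If $h\leq1$, then $AJ\leq l$. Call $k$ heavy if $m_k\geq e^{(1-\beta)x_k}$. If $k$ is large and some $y\in[x_k,x_{k+1})$ satisfies the inequality of (B) with $\beta/2$ in place of $\beta$, then $k$ or $k+1$ is heavy. For large $l$, such $y$ fill a subset of $[x_{l+2},x_{l+AJ-2}]$ of measure at least $\delta^2AJh/4\geq4Jh$. So there are at least $2J$ heavy integers in $[l+2,l+AJ-1]$. We choose among them $Y_l=\{k_1,\dots,k_J\}$ with $k_{i+1}\geq k_i+2$. Then
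$$\phi_{k_i}(s)=e^{-x_ls}\int e^{-hus}d\mu_i(u),$$
where $\mu_i$ is a probability measure on $[k_i-l,k_i-l+1]\subset[0,AJ]$.

Let $p$ be a real polynomial of degree less than $J$. By the mean value theorem, $\int p\,d\mu_i=p(u_i)$ for some $u_i\in[k_i-l,k_i-l+1]$, and $|u_i-u_j|\geq|i-j|$. For $u\in[0,1]$, Lagrange's formula gives
$$|p(u)|\leq\sum_{i=1}^J\frac{(AJ)^{J-1}}{(i-1)!\,(J-i)!}|p(u_i)|\leq e^{2AJ}\max_i\Big|\int p\,d\mu_i\Big|.$$
By duality, there are real numbers $b_i(u)$ with $\sum_i|b_i(u)|\leq e^{2AJ}\leq e^{\beta x_l}$ such that $p(u)=\sum_ib_i(u)\int p\,d\mu_i$ for all polynomials $p$ of degree less than $J$, real or complex.

We set $b_{l,k_i}(x_l+hu)=b_i(u)$ and apply this identity to the Taylor polynomial of $u\mapsto e^{-hus}$. With $R=\max_K|s|$, the Taylor remainder on $[0,AJ]$ is at most $(hAJR)^J/J!\leq(eARh)^J$. The norm to be estimated is therefore at most $2(e^{2A+1}ARh)^J$. For large $l$, this is less than $e^{-2x_l}$ provided $e^{2A+1}ARh\leq e^{-12A/\beta}$.
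\end{proof}

\begin{lemma}\label{lem:runge}
Let $K$ be a rectangle of height less than $2\pi/h$, let $\theta>\max_K\sigma$ and let $g$ be entire. For all $L\geq0$ and $\veps>0$, there is a finitely supported sequence $(t_l)_{l\geq L}$ such that $|t_l|\leq\veps e^{\theta x_l}$ and $\|g(s)-\sum_lt_le^{-x_ls}\|_K\leq\veps$.
\end{lemma}

\begin{proof}
The map $u=e^{h(\theta-s)}$ is injective near $K$. It sends $K$ onto an annular sector $K^*$ which is disjoint from the closed unit disc $\overline{\mathbb D}$, and $K^*\cup\overline{\mathbb D}$ has connected complement. Runge's theorem gives a polynomial $\sum_jc_ju^j$ which is bounded by $\veps$ on $\overline{\mathbb D}$ and is as close as we wish to $u^{-L}g(s(u))$ on $K^*$. Then $|c_j|\leq\veps$, and we take $t_l=c_{l-L}e^{\theta x_l}$.
\end{proof}

\begin{lemma}\label{lem:onevar}
Let $1<p<2$ and $p'=p/(p-1)$. There is $C_p>0$ such that, for all $r\geq0$ and all finitely supported families $(g_q)_{q\in\QQ}$ of nonnegative numbers,
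$$\sum_qg_q^2+2r\sum_qg_qg_{q+1}\leq(1+C_pr^{p'})\Big(\sum_qg_q^p\Big)^{2/p}.$$
\end{lemma}

\begin{proof}
Assume that $\sum_qg_q^p=1$ and write $\max_qg_q^p=1-t$. Then
$$\sum_qg_q^2\leq(1-t)^{(2-p)/p}\leq1-\tfrac{2-p}pt.$$
Isolating the two products which contain a chosen largest term, we also find $\sum_qg_qg_{q+1}\leq2t^{1/p}+t^{2/p}\leq3t^{1/p}$. Finally, $6rt^{1/p}\leq\frac{2-p}pt+C_pr^{p'}$ by Young's inequality.
\end{proof}

\section{Convergence of the distribution of the translates}\label{sec:conv}

Let $V$ be the $\QQ$-span of the $\lambda_n$, with the discrete topology. Let $G$ be the compact group of its characters $\chi$, and let $\PP$ be the Haar probability measure of $G$. The random variables $\chi(v)$, $v\in V$, are orthonormal.

If $K'$ is a compact neighbourhood of a compact set $K$, Cauchy's formula shows that a random function $F$, holomorphic near $K'$, satisfies
\begin{equation}\label{eq:cauchy}
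\EE\|F\|_K\leq C(K,K')\sup_{s\in K'}\EE|F(s)|
\end{equation}
on any probability space. Since $\sigma_2(D)\leq1/2$, the series
$$D(s,\chi)=\sum_na_n\chi(\lambda_n)e^{-\lambda_ns}$$
therefore converges in $L^1(\PP;\mathcal C(K))$ for every compact $K\subset\{\sigma>1/2\}$. The next statement is of a standard type (see \cite{Mine} for the Hurwitz zeta function). We prove it to make clear that no independence is needed.

\begin{proposition}\label{prop:limit}
Let $K\subset\{1/2<\sigma<1\}$ be a rectangle, let $f\in\mathcal C(K)$ and let $\veps>0$. Then
$$\ldens\{\tau>0:\ \|D(\cdot+i\tau)-f\|_K<\veps\}\geq\PP\big(\|D(\cdot,\chi)-f\|_K<\veps\big).$$
\end{proposition}

\begin{proof}
Let $D_X$ be the series obtained by multiplying $a_n$ by $\exp(-e^{\lambda_n}/X)$. Then $\chi\mapsto D_X(\cdot,\chi)$ is continuous from $G$ to $\mathcal C(K)$, and $D_X(s+i\tau)=D_X(s,\chi_\tau)$ with $\chi_\tau(v)=e^{-iv\tau}$. By Weyl's criterion, $(\chi_\tau)_{\tau>0}$ is equidistributed in $G$. Hence, if $\tau$ is uniform in $[\tau_0,T]$, the law of $D_X(\cdot+i\tau)$ tends to that of $D_X(\cdot,\chi)$ as $T\to+\infty$. Moreover, $D_X(\cdot,\chi)\to D(\cdot,\chi)$ in $L^1(\PP;\mathcal C(K))$ as $X\to+\infty$. By \cite[Theorem 3.2]{Bil} and the portmanteau theorem, it is enough to prove that, for some large $\tau_0$,
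\begin{equation}\label{eq:smooth}
\lim_{X\to+\infty}\limsup_{T\to+\infty}\frac1T\int_{\tau_0}^T\|D(\cdot+i\tau)-D_X(\cdot+i\tau)\|_K\,d\tau=0.
\end{equation}

Choose $\beta>0$ and a compact neighbourhood $K'\subset\{1/2+2\beta<\sigma<1\}$ of $K$. For $s\in K'$,
$$D_X(s+i\tau)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}D(s+i\tau+z)\Gamma(z)X^zdz.$$
By (A) and the submean inequality, $D$ grows at most polynomially as $t\to+\infty$, locally uniformly in $\sigma>1/2$. We move the part $|\Im z|\leq\tau/2$ of the contour to $\Re z=-\beta$, crossing the pole at $0$. This gives
\begin{multline*}
|D(s+i\tau)-D_X(s+i\tau)|\\
\leq X^{-\beta}\int_{-\tau/2}^{\tau/2}|D(s-\beta+i(\tau+y))\Gamma(-\beta+iy)|\,dy+O_X(e^{-\tau/2}).
\end{multline*}
By (A), the mean of the right-hand side over $[\tau_0,T]$ is $O(X^{-\beta})+O_X(1/T)$, uniformly in $s\in K'$. Now \eqref{eq:smooth} follows from \eqref{eq:cauchy}.
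\end{proof}

\section{Perturbations of the Haar measure}\label{sec:key}

Let $V_n$ be the $\QQ$-span of $\lambda_1,\dots,\lambda_n$, with $V_0=\{0\}$, and let $\cF_n$ be the $\sigma$-algebra generated by the $\chi(v)$, $v\in V_n$. The family $(\lambda_n)_{n\in\cN}$ is a basis of $V$. In particular, for $n\in\cN$, the restriction of $\chi$ to $\QQ\lambda_n$ is independent of $\cF_{n-1}$ under $\PP$. We write $a_n=|a_n|u_n$ with $|u_n|=1$.

\begin{definition}
Let $h>0$. A \emph{control} is a sequence $W=(W_l)_{l\geq0}$ of complex random variables, all but finitely many of which vanish identically, such that $|W_l|\leq1/2$ and $W_l$ is $\cF_{n}$-measurable, where $n$ is the number of frequencies less than $x_l$. We put $w_n=\overline{u_n}W_l$ for $n\in I_l\cap\cN$, and $w_n=0$ for all other $n$, and we define
$$d\PP_W=\prod_{n\in\cN}\Big(1+2\Re\big(\overline{w_n}\chi(\lambda_n)\big)\Big)d\PP.$$
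\end{definition}

This is a finite product of factors with values in $[0,2]$, and $w_n$ is $\cF_{n-1}$-measurable. Integrating the factors from the last to the first, we see that $\PP_W$ is a probability measure and that, for $n\in\cN$ and $q\in\QQ\setminus\{0\}$,
\begin{equation}\label{eq:cond}
\EE_W\big(\chi(q\lambda_n)\,|\,\cF_{n-1}\big)=
\begin{cases}w_n&\text{if }q=1,\\ \overline{w_n}&\text{if }q=-1,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
From now on, $\|\cdot\|$ without a subscript is the norm of $L^2(\PP_W)$.

\begin{proposition}\label{prop:key}
For every $\rho\in(0,1/4)$, there is $\eta\in(0,\rho)$ with the following property. For all $\theta\in[1/2+\rho,1-\rho]$, $h>0$ and $L\geq0$, there is a constant $C(\theta,h,L)$ such that every control with $|W_k|\leq e^{(\theta-1)x_k}$ for $k\geq L$ satisfies
$$\Big\|\sum_{n\in I_l}c_na_n\big(\chi(\lambda_n)-w_n\big)\Big\|\leq C(\theta,h,L)\,e^{(\theta-\eta)x_l}$$
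for all $l\geq0$ and all complex numbers $c_n$ with $|c_n|\leq1$.
\end{proposition}

For the proof, we set
$$\nu=\frac{c\rho}{16},\qquad\eta=\frac{\nu\rho}8,\qquad\veps=\frac\eta4,\qquad\vartheta=\theta+\veps,\qquad p=\frac1\vartheta,$$
so that $1/2+\rho\leq\vartheta\leq1-\rho/2$. In this section, implied constants may depend on $D,\rho,\theta,h,L$, but not on $W$, $l$ or $(c_n)$. Let $r_n=\sup_G|w_n|$. Since $(1-\theta)p'>1$, assumption (C) yields
\begin{equation}\label{eq:rn}
\sum_{n\in\cR}r_n^{p'}\ll1.
\end{equation}
Let $V^*$ be the span of the $\lambda_n$, $n\in\cN\cap\cR$. If $m\notin\cN$, the expansion of $\lambda_m$ in the basis is a linear relation, so $m\in\cR$ and $\lambda_m\in V^*$.

The following lemma is obtained by tensorizing Lemma \ref{lem:onevar}, in the spirit of Bonami's proof of hypercontractivity \cite{Bon}. What matters is that the argument allows $w_n$ to be random.

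\begin{lemma}\label{lem:tensor}
Let $f:V\to\CC$ have finite support contained in $V^*$, and put $F_A=\sum_{v\in A}f(v)\chi(v)$ for $A\subset V$. If the support of $f$ is covered by finitely many pairwise disjoint cosets $A_i=v_i+V_{n_i}$, then
$$\|F_V\|^p\ll\sum_i\|F_{A_i}\|^p.$$
In particular,
\begin{equation}\label{eq:lp}
\|F_V\|\ll\|f\|_{\ell^p}\leq\|f\|_{\ell^1}^{2\vartheta-1}\|f\|_{\ell^2}^{2-2\vartheta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_n$ be the product of the $1+C_pr_k^{p'}$ over $k\leq n$, $k\in\cN\cap\cR$. By \eqref{eq:rn}, $H_n\ll1$. We show by induction on $n$ that
$$\|F_A\|^p\leq H_n\sum_{A_i\subset A}\|F_{A_i}\|^p$$
for each coset $A=v+V_n$ such that $A\cap\operatorname{supp}f$ is covered by the $A_i$ contained in $A$.

This is clear if $A$ is one of the $A_i$ or misses the support, which settles the case $n=0$. Otherwise, each $A_i\subset A$ lies in a single coset of $V_{n-1}$. If $n\notin\cN\cap\cR$, only one coset of $V_{n-1}$ contained in $A$ meets $V^*$, and we apply the induction hypothesis to it.

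If $n\in\cN\cap\cR$, let $A(q)=v+q\lambda_n+V_{n-1}$ for $q\in\QQ$. Then $F_A=\chi(v)\sum_q\chi(q\lambda_n)g_q$, where $g_q$ is $\cF_{n-1}$-measurable and $|g_q|=|F_{A(q)}|$. By \eqref{eq:cond}, the Cauchy--Schwarz inequality and Lemma \ref{lem:onevar},
$$\|F_A\|^2\leq\sum_q\|g_q\|^2+2r_n\sum_q\|g_q\|\,\|g_{q+1}\|\leq(1+C_pr_n^{p'})\Big(\sum_q\|F_{A(q)}\|^p\Big)^{2/p}.$$
The induction hypothesis for the $A(q)$ completes the step.

Taking $A=V_n$ with $n$ large gives the first assertion. For \eqref{eq:lp}, take the $A_i$ to be singletons and use H\"older's inequality.
\end{proof}

Applied directly, \eqref{eq:lp} bounds a sum of $M$ characters by $M^\vartheta$. We have to save a power of $M$, and this is where the bound on $\cE$ is used.

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may suppose that $l$ is large. Put $x=x_{l+1}$ and $M=e^{(1+\veps)x}$. By \eqref{eq:cond}, the terms with $n\in\cN$ are martingale differences under $\PP_W$. Their sum has norm at most $(\sum_{n\in I_l}|a_n|^2)^{1/2}\ll e^{(1/2+\veps)x}$, which is acceptable.

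Let $\Sigma=\{\lambda_m:\ m\in I_l\setminus\cN\}\subset V^*$. By (C), we have $\card\Sigma\leq M$, $\cE(x)\ll M^{2-c}$, and $|a_m|\leq M^\veps$ for $\lambda_m\in\Sigma$. We shall show that, for every $f$ supported in $\Sigma$ with $|f|\leq1$,
\begin{equation}\label{eq:goal}
\|F_\Sigma\|\ll xM^{\vartheta-\nu\rho/4}.
\end{equation}
This is enough, since $(1+\veps)(\veps+\vartheta-\nu\rho/4)\leq\theta-5\eta/4$. If $\card\Sigma\leq M^{1-\nu}$, then \eqref{eq:goal} follows from \eqref{eq:lp}, so we assume the contrary.

\smallskip
\noindent\emph{Step 1: a partition of $\Sigma$.} For $v\in\Sigma$, let $n(v)\geq1$ be the least $n$ such that $\Sigma\cap(v+V_n)$ has more than $M^{1-\nu}$ elements. We call $\Sigma\cap(v+V_{n(v)-1})$ the \emph{cell} of $v$, and $\Sigma\cap(v+V_{n(v)})$ the \emph{parent} of this cell. Since these two sets differ, $n(v)\in\cN\cap\cR$ and $\lambda_{n(v)}\leq x$.

The function $n(\cdot)$ is constant on each cell, and two cosets of spaces $V_n$ which meet are nested. Hence the cosets $v+V_{n(v)-1}$ are pairwise equal or disjoint. The cells thus form a partition of $\Sigma$ into sets of at most $M^{1-\nu}$ elements. A cell is \emph{small} if it has fewer than $M^\nu$ elements.

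\smallskip
\noindent\emph{Step 2: the cells which are not small.} Let $M^\nu\leq B\leq M^{1-\nu}$ and let $\mathcal A$ be the family of cells $A$ with $B\leq\card A<2B$. It has at most $M/B$ members. Lemma \ref{lem:tensor} and H\"older's inequality give
$$\Big\|\sum_{A\in\mathcal A}F_A\Big\|^2\ll(M/B)^{2\vartheta-1}\,\EE_W\sum_{A\in\mathcal A}|F_A|^2.$$
Expanding the squares, we get
$$\sum_{A\in\mathcal A}|F_A|^2\leq M+\sum_{v\neq0}R(v)\chi(v),$$
where $|R(v)|$ is at most the number of ways of writing $v=\lambda_m-\lambda_{m'}$ with $\lambda_m$ and $\lambda_{m'}$ in the same member of $\mathcal A$. Two different representations of some $v\neq0$ yield a solution counted by $\cE(x)$. Hence
$$\|R\|_{\ell^1}\leq2MB,\qquad\|R\|_{\ell^2}^2\leq2MB+\cE(x)\ll M^{2-\nu}.$$
We apply \eqref{eq:lp} to $R$ and obtain
\begin{align*}
\Big\|\sum_{A\in\mathcal A}F_A\Big\|^2&\ll(M/B)^{2\vartheta-1}\Big(M+(MB)^{2\vartheta-1}M^{(2-\nu)(1-\vartheta)}\Big)\\
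&=M^{2\vartheta}\big(B^{1-2\vartheta}+M^{-\nu(1-\vartheta)}\big)\ll M^{2\vartheta-\nu\rho/2}.
\end{align*}
Summing over $O(x)$ dyadic values of $B$, we see that these cells contribute an amount compatible with \eqref{eq:goal}.

\smallskip
\noindent\emph{Step 3: the small cells.} Any two parents are nested or disjoint, and each has more than $M^{1-\nu}$ elements. So there are at most $M^\nu$ minimal parents. Choose a point in each of them. Every parent contains a chosen point, and we assign each small cell to one chosen point of its parent. It suffices to show that, for each chosen point $v_0$, the sum $S$ of the $F_A$ over the small cells assigned to $v_0$ satisfies
\begin{equation}\label{eq:small}
\|S\|\ll xM^{\vartheta-4\nu}.
\end{equation}

The cell which contains $v_0$, if it is among them, contributes at most $M^\nu$, and we discard it. Each of the others is of the form $\Sigma\cap(v_0+q\lambda_n+V_{n-1})$, where $n$ is the value of $n(\cdot)$ on the cell and $q\in\QQ\setminus\{0\}$. Different cells have different labels $(n,q)$. Therefore
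$$\overline{\chi(v_0)}\,S=\sum_nZ_n,\qquad Z_n=\sum_{q\neq0}\chi(q\lambda_n)g_{n,q}.$$
Here $g_{n,q}$ is the sum of $f(\lambda_m)\chi(\lambda_m-v_0-q\lambda_n)$ over the cell with label $(n,q)$, and is $0$ if there is no such cell. It is $\cF_{n-1}$-measurable. By \eqref{eq:cond},
$$\EE_W(Z_n\,|\,\cF_{n-1})=w_ng_{n,1}+\overline{w_n}g_{n,-1}.$$
The variables $Z_n-\EE_W(Z_n\,|\,\cF_{n-1})$ are orthogonal. Since each factor of the Riesz product is at most $2$, the square of the norm of their sum is at most
$$\sum_n\|Z_n\|^2\leq2\sum_{n,q}\|g_{n,q}\|^2\leq2\sum_{A\text{ small}}(\card A)^2\leq2M^{1+\nu}.$$
This is acceptable, as $(1+\nu)/2\leq\vartheta-4\nu$.

We are left with $\sum_nw_ng_{n,1}$ and $\sum_n\overline{w_n}g_{n,-1}$. There are $O(M^{1-c/2})$ indices $n\in\cR$ with $\lambda_n\leq(1-c/2)x$. By H\"older's inequality and \eqref{eq:rn}, they contribute at most
$$2M^\nu\sum_{n\in\cR,\ \lambda_n\leq(1-c/2)x}r_n\ll M^{\nu+(1-c/2)\vartheta}\leq M^{\vartheta-4\nu}.$$

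The other indices lie in $O(x)$ blocks $I_k$. On such a block, $w_n=\overline{u_n}W_k$ with
$$|W_k|\ll e^{-(1-\theta)(1-c/2)x}\leq M^{-(1-\vartheta)(1-c/2)}.$$
Its contribution to the first sum is $W_k\sum_vR(v)\chi(v)$, where $R$ is a deterministic function supported in $V^*$. The number $|R(v)|$ is at most the number of $m$ such that $\lambda_m$ lies in a cell with label $(n,1)$, for some $n\in I_k$, and $\lambda_m-\lambda_n=v+v_0$. Each $m$ is counted at most once, so $\|R\|_{\ell^1}\leq M$.

If $m\neq m'$ are counted for the same $v$, with labels $(n,1)$ and $(n',1)$, then $\lambda_m+\lambda_{n'}=\lambda_{m'}+\lambda_n$. This solution is counted by $\cE(x)$, because $m\notin\cN$ and $n\in\cN$, so that $m\notin\{m',n\}$. Thus $\|R\|_{\ell^2}^2\leq M+\cE(x)\ll M^{2-c}$. By \eqref{eq:lp}, the contribution of the block has norm
$$\ll M^{-(1-\vartheta)(1-c/2)}M^{2\vartheta-1}M^{(2-c)(1-\vartheta)}=M^{\vartheta-c(1-\vartheta)/2}\leq M^{\vartheta-4\nu}.$$
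The second sum is treated in the same way, the equation being $\lambda_m+\lambda_n=\lambda_{m'}+\lambda_{n'}$. This proves \eqref{eq:small}, and hence \eqref{eq:goal}.
\end{proof}

\section{Support of the limit measure}\label{sec:support}

\begin{theorem}\label{thm:support}
Let $K\subset\{1/2<\sigma<1\}$ be a rectangle, let $f$ be a polynomial and let $\veps>0$. Then $\PP(\|D(\cdot,\chi)-f\|_K<\veps)>0$.
\end{theorem}

\begin{proof}
Since $\PP_W$ has a bounded density with respect to $\PP$, it is enough to find a control $W$ for which this event has positive $\PP_W$-probability.

\smallskip
\noindent\emph{Step 1: the parameters.} Choose $\rho>0$ with $K\subset\{1/2+3\rho\leq\sigma\leq1-3\rho\}$, and a compact neighbourhood $K'\subset\{\sigma\geq1/2+2\rho\}$ of $K$. Let $\eta$ be given by Proposition \ref{prop:key}. Put $\theta_j=1-\rho-j\eta/2$ for $0\leq j\leq r$, where $r\geq1$ is the largest integer with $\theta_r\geq1/2+\rho$. Then $\theta_r<1/2+2\rho$.

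Put $\beta=\eta/16$ and fix $h$ so small that Lemmas \ref{lem:shift} and \ref{lem:runge} apply to $K$. We write $C(\theta,L)$ for $C(\theta,h,L)$. Let $L_0$ be so large that Lemma \ref{lem:shift} holds for all $l\geq L_0$, that $e^{-\rho x_{L_0}}\leq1/2$, that $C(\theta_0,0)\leq e^{\eta x_{L_0}/4}$, and that
\begin{equation}\label{eq:L0}
\sum_{k\geq L_0}2ke^{-\eta x_k/8}<\frac13,\qquad\sum_{l\geq L_0}\Big(e^{x_l}+2\sum_{n\in I_l}|a_n|\Big)e^{-2x_l}<\frac\veps3.
\end{equation}
Set
$$g(s,\chi)=f(s)-\sum_{\lambda_n<x_{L_0}}a_n\chi(\lambda_n)e^{-\lambda_ns}.$$
Apply Lemma \ref{lem:runge} to $f$ and to each of the finitely many functions $a_ne^{-\lambda_ns}$ in this sum. We get an integer $L'\geq L_0$ and random variables $t_l$, $l\geq L_0$, which are affine functions of the $\chi(\lambda_n)$ with $\lambda_n<x_{L_0}$. They vanish for $l>L'$ and satisfy, for every $\chi$,
\begin{equation}\label{eq:target}
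|t_l|\leq e^{(\theta_0-\eta/4)x_l},\qquad\Big\|g(s,\chi)-\sum_lt_le^{-x_ls}\Big\|_K\leq\frac\veps3.
\end{equation}
Next we choose successively integers $2L'<L_1<\dots<L_r<L^*$ such that
\begin{gather}
C(\theta_{j-1},L_{j-1})\leq e^{\eta x_l/4}\qquad\text{for }1\leq j\leq r\text{ and }l\geq L_j/2,\label{eq:Lj}\\
C(K,K')\,C(\theta_r,L_r)\sum_{l\geq L^*}e^{-\eta x_l}<\frac\veps9.\label{eq:Lstar}
\end{gather}
For $k\geq L_0$, let $\theta(k)=\theta_j$, where $j\leq r$ is the largest index with $L_j\leq k$.

\smallskip
\noindent\emph{Step 2: the control.} Let $Y$ be the union of the sets $Y_l$, $L_0\leq l<L^*$. We define $W_k$ by induction on $k$, and we write $\xi_n=\chi(\lambda_n)-w_n$. If $k\notin Y$, put $W_k=0$. If $k\in Y$, put
$$U_k=\sum_{\substack{L_0\leq l<L^*\\ k\in Y_l}}\Big(t_lb_{l,k}(x_l)-\sum_{n\in I_l}b_{l,k}(\lambda_n)a_n\xi_n\Big),$$
and
$$W_k=\begin{cases}U_k/m_k&\text{if }|U_k|\leq e^{(\theta(k)-\beta)x_k},\\0&\text{otherwise.}\end{cases}$$
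Only indices $l\in[k/2,k)$ occur in $U_k$, so the definition makes sense and $W_k$ has the required measurability. Moreover, $|W_k|\leq e^{(\theta(k)-1)x_k}\leq1/2$ for $k\geq L_0$. Thus $W$ is a control, and Proposition \ref{prop:key} applies to it with $(\theta,L)=(\theta_0,0)$ and with each pair $(\theta_j,L_j)$.

Let $k\in Y$ and $\theta(k)=\theta_j$. If $j\geq1$, every $l$ occurring in $U_k$ satisfies $l\geq L_j/2$, and $t_l=0$. We use the proposition with $(\theta_{j-1},L_{j-1})$, together with \eqref{eq:Lj} and the equality $\theta_{j-1}-\eta=\theta_j-\eta/2$. If $j=0$, we use it with $(\theta_0,0)$, together with \eqref{eq:target}. In both cases,
$$\|U_k\|\leq2ke^{(\theta(k)-\eta/4+\beta)x_k}.$$
By Markov's inequality, $\PP_W(m_kW_k\neq U_k)\leq2ke^{-\eta x_k/8}$. So, by \eqref{eq:L0}, the event
$$\Omega_1=\{m_kW_k=U_k\text{ for all }k\in Y\}$$
has $\PP_W$-probability greater than $2/3$.

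\smallskip
\noindent\emph{Step 3: the approximation.} Put $\Delta_l(s)=\sum_{n\in I_l}a_n\xi_ne^{-\lambda_ns}$. For $s\in K'$, we apply Proposition \ref{prop:key} with $(\theta_r,L_r)$ and $c_n=e^{-(\lambda_n-x_l)s}$. Since $\sigma>\theta_r$, we get $\EE_W|\Delta_l(s)|\leq C(\theta_r,L_r)e^{-\eta x_l}$. By \eqref{eq:cauchy} and \eqref{eq:Lstar}, the event
$$\Omega_2=\Big\{\sum_{l\geq L^*}\|\Delta_l\|_K\leq\frac\veps3\Big\}$$
also has $\PP_W$-probability greater than $2/3$.

The definition of $w_n$ gives $\sum_{n\in I_k}a_nw_ne^{-\lambda_ns}=m_kW_k\phi_k(s)$. Hence, almost surely,
$$D(\cdot,\chi)-f=-g(\cdot,\chi)+\sum_{k\in Y}m_kW_k\phi_k+\sum_{l\geq L_0}\Delta_l.$$
On the other hand, Lemma \ref{lem:shift}, the bound $|\xi_n|\leq2$ and \eqref{eq:L0} show that
$$\Big\|\sum_{k\in Y}U_k\phi_k(s)-\sum_lt_le^{-x_ls}+\sum_{L_0\leq l<L^*}\Delta_l(s)\Big\|_K<\frac\veps3.$$
Combining this with \eqref{eq:target}, we find $\|D(\cdot,\chi)-f\|_K<\veps$ almost surely on $\Omega_1\cap\Omega_2$. This event has $\PP_W$-probability at least $1/3$.
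\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Mergelyan's theorem, we may assume that the function to be approximated is a polynomial. We may then enlarge the compact set to a rectangle contained in the strip. The result follows from Proposition \ref{prop:limit} and Theorem \ref{thm:support}.
\end{proof}

\section{Examples}\label{sec:examples}

Let $D$ be as in Theorem \ref{thm:poly}. After reordering and merging finitely many terms, $D$ is a general Dirichlet series. We keep the labelling $\lambda_n=\log P(n)$ for $n\geq n_0$, where $n_0$ is large. We have
$$\sigma_a(D)=\frac{q+1}d,\qquad\sigma_0:=\sigma_2(D)=\frac{2q+1}{2d},\qquad\kappa=\frac1d.$$
Moreover, $\card\{n:\ \lambda_n\leq x\}\asymp e^{x/d}$ and $|a_n|=e^{(q/d+o(1))\lambda_n}$. So the last two conditions in (C) hold. It remains to check (A), the bound on $\cE$, and (B).

\subsection{Mean squares}

The next lemma is classical for the Lerch zeta function. It is close to results of \cite{Bay,BK}, which are stated for independent frequencies.

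\begin{lemma}\label{lem:A}
$D$ satisfies {\rm(A)}.
\end{lemma}

\begin{proof}
Assume that $|\omega|\leq\pi$ and let $\sigma$ stay in a compact subset of $(\sigma_0,+\infty)$. Let $|t|\leq T$ and $N=\lceil AT\rceil$, where $A$ is a large constant and $T\geq1$. On $[N,+\infty)$, the function $\varphi(u)=(\omega u-t\log P(u))/2\pi$ has a monotonic derivative with $|\varphi'|\leq3/4$. By van der Corput's lemma \cite[Lemma 4.8]{Tit},
$$\sum_{N<n\leq N'}e^{2\pi i\varphi(n)}=\int_N^{N'}e^{2\pi i\varphi(u)}du+O(1).$$
If $\omega\neq0$, then $|\varphi'|\geq|\omega|/4\pi$ and the integral is $O(1)$ as well. The weight $Q(u)(\log u)^\gamma P(u)^{-\sigma}$ tends to $0$, and its variation on $[N,+\infty)$ is $O(N^{-1/4})$. Summing by parts, we obtain, first for $\sigma>\sigma_a(D)$,
$$D(s)=\sum_{n\leq N}a_ne^{-\lambda_ns}+\mathbf 1_{\omega=0}\int_N^{+\infty}Q(u)(\log u)^\gamma P(u)^{-s}du+R_N(s).$$
Here $R_N$ is holomorphic in $\{\sigma>\sigma_0,\ |t|<T\}$ and $R_N(s)=O(1)$.

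The substitution $v=\log P(u)$ turns the integral into $\int_{\lambda_N}^{+\infty}\Phi(v)e^{-sv}dv$. For large $v$, $P^{-1}(e^v)$ is $e^{v/d}$ times a convergent power series in $e^{-v/d}$ with nonzero constant term. Hence $\Phi$ is holomorphic in a right half-plane, where $|\Phi(v)|\ll e^{\sigma_a(D)\Re v}|v|^{|\gamma|}$. For $t>0$, we may turn the path of integration to $v=\lambda_N-iy$, $y\geq0$. This continues the integral to $\{t>0\}$. For $t\geq1$, it also bounds it by $O(N^{q+1-d\sigma}(\log N)^{|\gamma|}/t)$, which is $O(1)$ if $T/2\leq t\leq T$.

Thus $D$ continues to $\{\sigma>\sigma_0,\ t>0\}$. Since $\lambda_{n+1}-\lambda_n\gg1/n$, the Montgomery--Vaughan mean value theorem \cite{MV} gives
$$\int_{T/2}^T|D(\sigma+it)|^2dt\ll T+\sum_{n\leq N}(T+n)|a_n|^2e^{-2\lambda_n\sigma}\ll T.$$
We conclude by summing over dyadic intervals.
\end{proof}

\subsection{Multiplicative relations between polynomial values}

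We first reduce to rational coefficients.

\begin{lemma}\label{lem:spec}
There is $\tilde P\in\QQ[X]$, with at least two distinct complex roots, such that every relation $\prod_iP(m_i)=\prod_jP(n_j)$ with positive integers $m_i,n_j$ implies $\prod_i\tilde P(m_i)=\prod_j\tilde P(n_j)$.
\end{lemma}

\begin{proof}
Write $P=b\prod_i(X-\alpha_i)$. Let $\mathcal B\subset\CC$ be the $\QQ$-algebra generated by $b$, $1/b$, the $\alpha_i$, and the inverses of the nonzero differences $\alpha_i-\alpha_j$. It is finitely generated, so there is a homomorphism $\psi:\mathcal B\to\overline\QQ$, whose image is a number field. If $P$ has two distinct roots, so has $\psi(P)$.

Otherwise, the only root $\alpha_1$ is irrational, and we can arrange that $\psi(\alpha_1)\notin\QQ$. This is automatic if $\alpha_1$ is algebraic. If it is transcendental, all but finitely many algebraic numbers occur as $\psi(\alpha_1)$ for some $\psi$, by \cite[Proposition 5.23]{AM}.

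In all cases, the norm $\tilde P$ of $\psi(P)$ from $\psi(\mathcal B)$ to $\QQ$ is suitable.
\end{proof}

We enlarge $n_0$ so that all real roots of $\tilde P$ are less than $n_0$.

\begin{lemma}\label{lem:C}
There is $c>0$ such that $\cE(x)=O(e^{(2/d-c)x})$.
\end{lemma}

\begin{proof}
We have to show that $P(n_1)P(n_2)=P(n_3)P(n_4)$ has $O(N^{2-c'})$ solutions in $[1,N]^4$ with $\{n_1,n_2\}\neq\{n_3,n_4\}$, for some $c'>0$.

If $P=X+\alpha-1$ with $\alpha$ irrational, there is none, since the equation forces $n_1+n_2=n_3+n_4$ and $n_1n_2=n_3n_4$. (See \cite{HSW} for longer products.) This is all that Theorem \ref{thm:lerch} requires.

In general, a solution with $n_1<n_0$ satisfies $n_3n_4\ll N$. Hence there are $O(N\log N)$ solutions with some $n_i<n_0$. The others satisfy
$$\tilde P(n_1)\tilde P(n_2)=\tilde P(n_3)\tilde P(n_4)\neq0.$$
For an integer polynomial with at least two distinct complex roots, of maximal multiplicity $e$, this equation has $2N^2+O_\veps(N^{2-1/(6e)+\veps})$ solutions in $[1,N]^4$. This is the case $k=2$ of a theorem of Wang and Xu \cite[Theorem 1.1]{WX}, a case first treated by Klurman, Shkredov and Xu \cite{KSX}. The trivial solutions account for $2N^2+O(N)$ of them.
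\end{proof}

The second case in the following proof is the argument of Chebyshev and Nagell \cite{Nag} on large prime factors. Cassels \cite{Cas} used it for the ideals $(n+\alpha)$.

\begin{lemma}\label{lem:B}
$D$ satisfies {\rm(B)}.
\end{lemma}

\begin{proof}
Let $\cN'$ be the set of $n\geq n_0$ such that $\log|\tilde P(n)|$ is not in the $\QQ$-span of the $\log|\tilde P(m)|$, $n_0\leq m<n$. For $n\in\cN'$, Lemma \ref{lem:spec} shows that $\lambda_n$ is not in the span of the $\lambda_m$, $n_0\leq m<n$. The remaining frequencies span a space of finite dimension, so $\cN'\setminus\cN$ is finite. Put
$$H(y)=\card\{n\in\cN':\ \lambda_n\in[y,y+h]\}.$$
We may assume that $h\leq1$. It is enough to find $\delta>0$, independent of $h$, such that for large $x$ we have $H(y)\gg_he^{y/d}/y$ on a subset of $[x,x+1/\delta]$ of measure at least $\delta$.

\smallskip
\noindent\emph{Case 1: all the roots of $\tilde P$ are rational.} Write $\tilde P=b\prod_i(A_iX+B_i)$ with coprime integers $A_i>0$ and $B_i$, where $(A_1,B_1)$ is lexicographically largest. If $p=A_1n+B_1$ is a large prime, then $0<A_im+B_i<p$ for all $i$ and all $n_0\leq m<n$. Thus $n\in\cN'$. The prime number theorem in arithmetic progressions gives $H(y)\gg_he^{y/d}/y$ for all large $y$.

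\smallskip
\noindent\emph{Case 2: $\tilde P$ has an irreducible factor $F\in\ZZ[X]$ of degree $e\geq2$.} Let $\varrho(k)$ be the number of roots of $F$ modulo $k$. The numbers $\varrho(p^j)$, $p$ prime, are bounded, and $\sum_{p\leq N}\varrho(p)\log p/p=\log N+O(1)$ (see \cite{Nag}). Consequently, the primes $p\leq N$ contribute at most
$$\sum_{p\leq N}\log p\,\Big(\frac{\varrho(p)N}p+O\Big(\frac N{p^2}+\frac{\log N}{\log p}\Big)\Big)=N\log N+O(N)$$
to the sum $\sum_{n_0\leq n\leq N}\log|F(n)|=eN\log N+O(N)$. For large $N$, it follows that $F(n)$ has a prime factor greater than $N$ for at least $N/3$ values of $n\in[n_0,N]$.

Consider the matrix $(\operatorname{ord}_p\tilde P(n))$, with rows indexed by the primes $p>N$ and columns indexed by $n\in[n_0,N]$. It has at least $N/3$ nonzero columns, and each row has at most $\deg\tilde P$ nonzero entries. A set of rows spanning the row space has a nonzero entry in every nonzero column. So the rank is at least $N/(3\deg\tilde P)$. The columns indexed by $\cN'$ span all the others, whence
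$$\card(\cN'\cap[1,N])\geq N/(3\deg\tilde P).$$

There is therefore $\Lambda>1$ such that, for large $x$, at least $e^{x/d}$ elements of $\cN'$ satisfy $\lambda_n\in[x+1,x+\Lambda]$. This gives $\int_x^{x+\Lambda}H(y)dy\geq he^{x/d}$. On the other hand, for large $x$ we have $H(y)\leq C_1he^{x/d}$ on $[x,x+\Lambda]$, where $C_1$ does not depend on $h$. Hence $H(y)\geq he^{x/d}/(2\Lambda)$ on a subset of $[x,x+\Lambda]$ of measure at least $1/(2C_1)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:poly} and \ref{thm:lerch}]
By Lemmas \ref{lem:A}, \ref{lem:C} and \ref{lem:B}, Theorem \ref{thm:main} applies to $D$. This proves Theorem \ref{thm:poly}, of which Theorem \ref{thm:lerch} is a special case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zeros}]
Let $K\subset\{\sigma_1<\sigma<\sigma_2\}$ be a closed disc with centre $s_0$ and radius $r$. Apply Theorem \ref{thm:lerch} with $f(s)=s-s_0$ and $\veps=r$. By Rouch\'e's theorem, $K+i\tau$ contains a zero for a set of $\tau$ of positive lower density. A given zero lies in $K+i\tau$ only for a set of $\tau$ of measure at most $2r$.
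\end{proof}

When $\alpha$ is rational, the frequency $(\log(n+\alpha))$ fails (C), and our proof makes no use of the oscillation of the coefficients. If $\omega/2\pi$ is rational too, the problem reduces to Dirichlet $L$-functions (see \cite{LG}). One case of the Lerch zeta function is thus left untouched.

\begin{question}\label{q:rational}
Is $\zeta(\cdot;\alpha,\omega)$ strongly universal in $\{1/2<\sigma<1\}$ when $\alpha$ is rational and $\omega/2\pi$ is irrational?
\end{question}

\begin{thebibliography}{99}

\bibitem{AM} M.~F. Atiyah and I.~G. Macdonald, \emph{Introduction to commutative algebra}, Addison-Wesley, 1969.

\bibitem{Bag} B.~Bagchi, \emph{The statistical behaviour and universality properties of the Riemann zeta-function and other allied Dirichlet series}, Ph.D. thesis, Indian Statistical Institute, 1981.

\bibitem{Bay} F.~Bayart, \emph{Universality of general Dirichlet series with respect to translations and rearrangements}, arXiv:2205.05954.

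\bibitem{BK} F.~Bayart and A.~Kouroupis, \emph{On universality of general Dirichlet series}, Constr. Approx. (2026), arXiv:2402.00656.

\bibitem{Bil} P.~Billingsley, \emph{Convergence of probability measures}, 2nd ed., Wiley, 1999.

\bibitem{Bon} A.~Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier \textbf{20} (1970), 335--402.

\bibitem{Cas} J.~W.~S. Cassels, \emph{Footnote to a note of Davenport and Heilbronn}, J. London Math. Soc. \textbf{36} (1961), 177--184.

\bibitem{Gon} S.~M. Gonek, \emph{Analytic properties of zeta and $L$-functions}, Ph.D. thesis, University of Michigan, 1979.

\bibitem{HSW} W.~Heap, A.~Sahay and T.~D. Wooley, \emph{A paucity problem associated with a shifted integer analogue of the divisor function}, J. Number Theory \textbf{242} (2023), 660--668.

\bibitem{KSX} O.~Klurman, I.~D. Shkredov and M.~W. Xu, \emph{On the random Chowla conjecture}, Geom. Funct. Anal. \textbf{33} (2023), 749--777.

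\bibitem{LG} A.~Laurin\v cikas and R.~Garunk\v stis, \emph{The Lerch zeta-function}, Kluwer, 2002.

\bibitem{LSS} A.~Laurin\v cikas, W.~Schwarz and J.~Steuding, \emph{The universality of general Dirichlet series}, Analysis \textbf{23} (2003), 13--26.

\bibitem{Mine} M.~Mine, \emph{New developments toward the Gonek Conjecture on the Hurwitz zeta-function}, arXiv:2305.01262.

\bibitem{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Hilbert's inequality}, J. London Math. Soc. (2) \textbf{8} (1974), 73--82.

\bibitem{Nag} T.~Nagell, \emph{G\'en\'eralisation d'un th\'eor\`eme de Tchebycheff}, J. Math. Pures Appl. (8) \textbf{4} (1921), 343--356.

\bibitem{Rig} M.~Righetti, \emph{A note on the universality of Hurwitz-Lerch zeta functions}, arXiv:1612.00726.

\bibitem{SS} A.~Sourmelidis and J.~Steuding, \emph{On the value-distribution of Hurwitz zeta-functions with algebraic parameter}, Constr. Approx. \textbf{55} (2022), arXiv:1807.04124.

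\bibitem{Tit} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{Vor} S.~M. Voronin, \emph{A theorem on the ``universality'' of the Riemann zeta function}, Math. USSR-Izv. \textbf{9} (1975), 443--453.

\bibitem{WX} V.~Y. Wang and M.~W. Xu, \emph{Paucity phenomena for polynomial products}, arXiv:2211.02908.

\end{thebibliography}

\end{document}
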